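\documentclass{article}
\usepackage[a4paper,vmargin=3cm,hmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}

\title{The universal jump of the Ohmic spin-boson model\\ and of the inverse-square Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the order parameter $M$ of the Ohmic spin-boson model satisfies $\alpha_cM^2=1$ at the critical coupling $\alpha_c$, for every tunnelling amplitude and every cutoff. The same proof gives $2\beta_cM^2=1$ for ferromagnetic Ising chains with interaction asymptotic to $1/r^2$. This is the universal jump predicted by the scaling theory of Anderson, Yuval and Hamann. The proof combines the Trotter--Kato expansion of the heat semigroup with the Lee--Yang theorem. As applications, we show that the critical curve is continuous and that an ordered phase with infinite susceptibility is always present.
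\end{abstract}

\section{Introduction}

The spin-boson model is the basic example of a quantum system with dissipation \cite{Leggett}. For an Ohmic bath it has a phase transition at zero temperature, beyond which the two-level system is localized. The same transition occurs in the anisotropic Kondo problem and in the Ising chain with interaction $1/r^2$.

Thouless \cite{Thouless} argued that the order parameter $M$ is discontinuous at this transition. In the normalization used below, a domain wall in a system of length $L$ has energy $\alpha M^2\log L$ and entropy $\log L$, so order requires $\alpha M^2\ge1$. The scaling theory of Anderson, Yuval and Hamann \cite{AYH,AY} predicts more. At the critical point there should be equality,
\begin{equation}\label{eq:jump}
\alpha_cM(\alpha_c)^2=1,
\end{equation}
although both factors depend on the details of the model. Simulations support this prediction \cite{LM}.

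The existence of the transition was proved by Fr\"ohlich and Spencer \cite{FS} for the chain, and by Spohn and D\"umcke \cite{SD} for the spin-boson model. Aizenman, Chayes, Chayes and Newman \cite{ACCN} proved the inequality of Thouless, building on \cite{AN}; for the spin-boson model see \cite{Spohn}. Imbrie and Newman \cite{IN} showed that $\alpha_c\to1$ when the nearest-neighbour coupling tends to infinity, so \eqref{eq:jump} holds asymptotically in that limit. Duminil-Copin, Garban and Tassion \cite{DGT} gave short proofs of the lattice results. To our knowledge, \eqref{eq:jump} has not been proved for any fixed interaction. In this paper we prove it for both models.

The Hamiltonian of the spin-boson model is
\[
H^\e=\int_0^\infty\omega\,a_\omega^\dagger a_\omega\,d\omega+\Delta\sigma_z+\sigma_x\int_0^\infty g_\omega(a_\omega+a_\omega^\dagger)\,d\omega+\e\sigma_x,
\qquad g_\omega^2=\frac\alpha2\,\omega\chi(\omega),
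\]
where $\alpha,\Delta>0$ and $\e\in\R$. The cutoff $\chi\ge0$ is bounded and satisfies $\chi(0+)=1$ and $\int_0^\infty\omega\chi(\omega)\,d\omega<\infty$. With $E(\e)=\inf\Spec H^\e$, the order parameter is
\begin{equation}\label{eq:order}
M=\lim_{\e\downarrow0}\frac{E(0)-E(\e)}{\e}.
\end{equation}

With a single bosonic mode, $H^\e$ is the asymmetric quantum Rabi model. Reyes-Bustos \cite{RB}, extending \cite{RW}, computed its heat kernel by writing the Trotter--Kato product as a sum over spin paths and integrating out the boson exactly. In the resulting series the bias enters only through an exponential that is linear in the path. We start from the same expansion, which for a continuum of modes is the Ising representation of \cite{SD}. It allows us to make the bias time dependent and complex, and to apply the Lee--Yang theorem.

The main contribution of the paper is the following. Multiscale arguments \cite{NS,IN,DGT} show that order is stable once a long interval with \emph{free} boundary conditions has, with high probability, a magnetization of size $\theta$ with $\alpha\theta^2>1$. The number $M$, however, is defined with plus boundary conditions. Removing them costs an energy of order $\log L$, and at the critical point one cannot compensate by raising the coupling. We prove that the free interval nevertheless has magnetization $\pm M$. Analytic continuation in the boundary field takes the place of raising the coupling.

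Section \ref{sec:main} contains the definitions and the main results. In Section \ref{sec:app} we apply them to the phase diagram. The proofs occupy Section \ref{sec:proof}.

Our argument gives no rates of convergence, so the predicted square-root behaviour of $M$ near $\alpha_c$ is not obtained. Since it depends on the Lee--Yang theorem, it also does not cover percolation or Potts models.

\section{Main results}\label{sec:main}

We treat two models together. In each, a configuration is a path $\sigma:\R\to\{\pm1\}$ with a reference law $\PP_0$, and the interaction is a kernel $K$.
\begin{itemize}
\item[(I)] \emph{Ising chain.} The path is constant on the cells $[i,i+1)$, $i\in\Z$, with independent uniform values. The kernel is $K(x,y)=\frac\alpha2W(\lfloor x\rfloor-\lfloor y\rfloor)$, where $W:\Z\to(0,\infty)$ is any even function with $r^2W(r)\to1$.
\item[(SB)] \emph{Spin-boson model.} The value $\sigma(0)$ is uniform, and the path changes sign at the points of an independent Poisson process of rate $\Delta$. The kernel is $K(x,y)=\frac\alpha2\int_0^\infty\omega\chi(\omega)e^{-\omega|x-y|}\,d\omega$.
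\end{itemize}
The letters $c,C$ denote positive constants that do not depend on the volume. In both models,
\begin{equation}\label{eq:K}
c\le(1+|x-y|^2)K(x,y)\le C,\qquad |x-y|^2K(x,y)\to\frac\alpha2\quad\text{as }|x-y|\to\infty.
\end{equation}

Let $\Lambda$ be a bounded interval with integer endpoints, and let $g$ be a bounded real function on $\Lambda$. The free measure is the probability measure
\[
d\mu_{\Lambda,g}=\frac1{Z_\Lambda(g)}\exp\Big(\iint_{x<y,\ x,y\in\Lambda}K(x,y)\sigma(x)\sigma(y)\,dx\,dy+\int_\Lambda g\sigma\Big)\,d\PP_0.
\]
Put $f_\Lambda(x)=\int_{\R\setminus\Lambda}K(x,y)\,dy$. This is comparable to $(1+\dist(x,\partial\Lambda))^{-1}$. The plus measure $\mu^+_{\Lambda,g}$ is $\mu_{\Lambda,g+f_\Lambda}$, conditioned in case (SB) on $\sigma=1$ at both endpoints. We omit $g$ when it is zero.

For an interval $I$, write $S_I=\int_I\sigma$ and $m_I=S_I/|I|$. For a constant field $h\ge0$ set
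\[
M_L(h)=\mu^+_{[0,L],h}(m_{[0,L]}),\qquad M_\infty(h)=\lim_{L\to\infty}M_L(h),\qquad M=M_\infty(0).
\]
In case (I), $M$ is the spontaneous magnetization. In case (SB) it agrees with \eqref{eq:order}, as we recall in Section \ref{sec:trotter}. We write $M(\alpha)$ when the coupling varies, and define $\alpha_c=\inf\{\alpha:M(\alpha)>0\}$. This number is finite by \cite{FS,SD}.

\begin{thm}\label{thm:main}
In both models, $M(\alpha)=0$ for $\alpha<\alpha_c$, $\alpha M(\alpha)^2>1$ for $\alpha>\alpha_c$, and
\[
\alpha_cM(\alpha_c)^2=1.
\]
\end{thm}

For the chain with Boltzmann weight $\exp(\beta\sum_{i<j}\sigma_i\sigma_j/(i-j)^2)$ we have $\alpha=2\beta$. Its magnetization therefore jumps from $0$ to exactly $(2\beta_c)^{-1/2}$.

The main step is a description of the free measure. The \emph{profile} of a path on $[0,L]$ is the function $x\mapsto\sigma(Lx)$ on $[0,1]$. We regard it as an element of the unit ball of $L^\infty[0,1]$ with the weak-$*$ topology, which is compact and metrizable.

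\begin{thm}\label{thm:free}
For every $\alpha$, including $\alpha_c$, the profile under $\mu_{[0,L]}$ converges in law as $L\to\infty$. The limit is the constant function $M$ or $-M$, each with probability $1/2$.
\end{thm}

This supplies the starting point for a multiscale argument, which gives the following.

\begin{prop}\label{prop:open}
If $\alpha M^2>1$, then $M$ stays positive under all sufficiently small changes of $\alpha$ and, in case (SB), of $\Delta$.
\end{prop}

The opposite inequality comes from a droplet estimate. It is a form of the bounds in \cite{ACCN,IN}, and we include a proof that covers both models.

\begin{prop}\label{prop:droplet}
If $M>0$, then $\mu^+_{[0,L]}(m_{[0,L]}\le M/2)\ge L^{2-2\alpha M^2-o(1)}$ as $L\to\infty$. In particular, $\alpha M^2\ge1$.
\end{prop}

\section{Applications to the phase diagram}\label{sec:app}

In this section we use the standard facts collected in Section \ref{sec:trotter}. In particular, $M$ is nondecreasing in $\alpha$ and upper semicontinuous in the parameters.

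\begin{cor}
In the spin-boson model, $\alpha_c$ and the size of the jump are continuous functions of $\Delta>0$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:droplet}, the set of $(\alpha,\Delta)$ with $M>0$ equals $\{\alpha M^2\ge1\}$, which is closed. Hence $\alpha_c$ is lower semicontinuous. By Theorem \ref{thm:main} and Proposition \ref{prop:open}, every point with $\alpha>\alpha_c(\Delta)$ is interior to this set. Hence $\alpha_c$ is upper semicontinuous. The jump equals $\alpha_c^{-1/2}$.
\end{proof}

Imbrie and Newman \cite{IN} found an ordered phase with infinite susceptibility when the nearest-neighbour coupling is large. Theorem \ref{thm:main} removes this restriction.

\begin{cor}
In both models there is $\alpha_*>\alpha_c$ such that
\[
\lim_{h\downarrow0}\frac{M_\infty(h)-M}{h}=\infty\qquad\text{for }\alpha_c\le\alpha<\alpha_*.
\]
At $\alpha=\alpha_c$, we have $h^{-\gamma}(M_\infty(h)-M)\to\infty$ for every $\gamma>0$.
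\end{cor}

\begin{proof}
Let $0\le s\le h\le1$ and $L=\lceil1/h\rceil$. Divide $[0,nL]$ into $n$ intervals of length $L$. Covariances are nonnegative by (P1). By (P3), the variance of $S_I$ on one of these intervals decreases when the spins outside it are set to $1$. Therefore
\[
M_{nL}'(s)\ge\frac1L\Var_{\mu^+_{[0,L],s}}(S_{[0,L]})\ge cL\,\mu^+_{[0,L]}(m_{[0,L]}\le M/2).
\]
The last step uses $M_L(s)\ge M$ and $sL\le2$. Integrate in $s$, let $n\to\infty$ and apply Proposition \ref{prop:droplet}. This gives
\[
M_\infty(h)-M\ge h^{2(\alpha M^2-1)+o(1)}.
\]
The number $2(\alpha M^2-1)$ vanishes at $\alpha_c$. By right continuity, it is less than $1$ on an interval $[\alpha_c,\alpha_*)$.
\end{proof}

\section{Proof of the universal jump}\label{sec:proof}

We first outline the argument. The Trotter--Kato formula reduces (SB) to a limit of finite ferromagnets, so the usual inequalities and the Lee--Yang theorem are available in both models.

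Analytic continuation then shows that an arbitrarily small multiple of $f_\Lambda$ produces the full magnetization $M$. Any stretch of path with positive average exerts a field of this size at a suitable stopping point. Hence the region between two such stretches is in the plus phase.

This restricts the possible limits of the profile to step functions with values $0$ and $\pm M$. Two further uses of the Lee--Yang theorem exclude the value $0$, and the FKG inequality excludes a change of sign. This proves Theorem \ref{thm:free}. The last two subsections compare the energy and the entropy of a domain wall.

\subsection{The Trotter--Kato expansion and correlation inequalities}\label{sec:trotter}

Choose eigenvectors $|\pm\rangle$ of $\sigma_x$ with $\sigma_z|\pm\rangle=-|\mp\rangle$. Let $\Psi$ be the tensor product of $(|+\rangle+|-\rangle)/\sqrt2$ with the vacuum. Write $H^\e=H_1+\Delta\sigma_z$, and let $1/\delta$ be a positive integer.

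The operator $H_1$ is diagonal in the spin, and $e^{-\delta\Delta\sigma_z}$ has entries $\cosh\delta\Delta$ and $\sinh\delta\Delta$. Summing over spin paths and evaluating the Gaussian integral for each path, as in \cite{RB}, gives
\[
\big\langle\Psi,(e^{-\delta H_1}e^{-\delta\Delta\sigma_z})^{L/\delta}\Psi\big\rangle
=e^{\Delta L}\,\E_0\exp\Big(\iint_{0<x<y<L}K(x,y)\sigma^\delta(x)\sigma^\delta(y)\,dx\,dy-\e\int_0^L\sigma^\delta\Big),
\]
where $\sigma^\delta(x)=\sigma(\delta\lfloor x/\delta\rfloor)$. Letting $\delta\to0$, we obtain
\begin{equation}\label{eq:heat}
\langle\Psi,e^{-LH^\e}\Psi\rangle=e^{\Delta L}Z_{[0,L]}(-\e).
\end{equation}
Moreover, $E(\e)=-\lim_{L\to\infty}L^{-1}\log\langle\Psi,e^{-LH^\e}\Psi\rangle$; see \cite{HHS}.

For fixed $\delta$, the spins on the cells of length $\delta$ form a finite Ising ferromagnet, which we call the \emph{$\delta$-chain}. Two cells are coupled by the integral of $K$ over their product. Adjacent cells have the additional coupling $\frac12\log\coth\delta\Delta$. In case (I), the $\delta$-chain means the model itself, with $\delta=1$.

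The following facts hold for finite ferromagnets \cite{FV,GHS,LY} and pass to the limit $\delta\to0$. They remain true if $K$ is replaced by a smaller nonnegative kernel.
\begin{itemize}
\item[(P1)] \emph{FKG.} For any real field and any fixed endpoint values, increasing functions are positively correlated. The measure increases stochastically with the field and the endpoint values.
\item[(P2)] \emph{Griffiths.} For $g\ge0$, expectations of products of spins under $\mu_{\Lambda,g}$ are nonnegative and increase with $g$, $K$ and $\Lambda$.
\item[(P3)] \emph{GHS.} For $g\ge0$, the covariance of two spins decreases as $g$ increases.
\item[(P4)] \emph{Lee--Yang.} For $g\ge0$, the function $t\mapsto Z_\Lambda(tg)$ has no zeros in $\Re t>0$. For $g>0$ and $I\subset\Lambda$, the function $t\mapsto\mu_{\Lambda,tg}(m_I)$ extends holomorphically to $\Re t>0$ with nonnegative real part.
\end{itemize}
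The passage to the limit in (P4) uses Hurwitz's theorem. For the last assertion, note that an extra field $s$ at one site multiplies the partition function by $\cosh s+\langle\sigma\rangle\sinh s$. This factor cannot vanish for $\Re s>0$.

We also use the following direct consequences of the definitions.
\begin{itemize}
\item[(P5)] Let $I\subset\Lambda$ have integer endpoints. Under $\mu_{\Lambda,g}$, given the path outside the interior of $I$, its law in $I$ is $\mu_{I,g'}$ with
\[
g'(x)=g(x)+\int_{\Lambda\setminus I}K(x,y)\sigma(y)\,dy.
\]
In case (SB) this law is conditioned on the endpoint values. For uniformly bounded fields, that conditioning changes the law of the path at distance at least $1$ from $\partial I$ by a density between $c$ and $C$.
\end{itemize}
The last statement holds because a unit interval has bounded interaction with the rest, and the transition probabilities of $\PP_0$ over unit time are positive.

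By (P1) and (P5), $LM_L(h)$ is subadditive in $L$. Thus $M_\infty(h)=\inf_LM_L(h)$. In particular, $M_\infty$ is upper semicontinuous in all parameters. It is nondecreasing in $h$ and in $\alpha$, and hence right continuous in each.

Since $\|f_{[0,L]}\|_1=O(\log L)$, the free and plus partition functions differ by a factor $L^{O(1)}$. For $0\le h\le1$ this gives
\begin{equation}\label{eq:pressure}
\log\frac{Z_{[0,L]}(h)}{Z_{[0,L]}(0)}=L\int_0^hM_L(s)\,ds+O(\log L).
\end{equation}
Together with \eqref{eq:heat}, it shows that the two definitions of $M$ agree.

\begin{lem}\label{lem:upper}
For every $\eta>0$ there are $\ell_0,h_0>0$ with the following property. If $I\subset\Lambda$, $|I|\ge\ell_0$ and $|g|\le h_0$ on $I$, then the event $|m_I|>M+\eta$ has probability at most $\eta$ under both $\mu_{\Lambda,g}$ and $\mu^+_{\Lambda,g}$.
\end{lem}

\begin{proof}
Choose $\ell$ and $h_0$ with $M_\ell(h_0)\le M+\eta/2$. Up to a set of length at most $\ell+2$, the interval $I$ is a union of consecutive intervals $B_j$ of length $\ell$ with integer endpoints. By (P1) and (P5), the conditional expectation of $m_{B_j}$ given the earlier blocks has modulus at most $M_\ell(h_0)$. The differences between the $m_{B_j}$ and these conditional expectations are bounded and orthogonal. Chebyshev's inequality finishes the proof.
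\end{proof}

\subsection{Weak boundary fields}

The next lemma uses analytic continuation in the boundary field. For earlier arguments of this type, see \cite{MMP}.

\begin{lem}\label{lem:weak}
Fix $t>0$. Under $\mu^+_\Lambda$ and under $\mu_{\Lambda,tf_\Lambda}$, we have $m_\Lambda\to M$ in probability as $|\Lambda|\to\infty$.
\end{lem}

\begin{proof}
The field $tf_\Lambda$ tends to zero uniformly at distance at least $|\Lambda|^{1/2}$ from $\partial\Lambda$. By Lemma \ref{lem:upper}, $(m_\Lambda-M)_+\to0$ in probability under each of these measures. It therefore suffices to show that the mean of $m_\Lambda$ is at least $M-o(1)$.

For $\mu_\Lambda^+$ this holds because $M_L(0)\ge M$. The lemma follows for $t=1$ by (P5), and then for $t\ge1$ by (P1).

The functions $F_\Lambda(t)=\mu_{\Lambda,tf_\Lambda}(m_\Lambda)$ are bounded by $1$ on the positive axis. By (P4) they form a normal family in $\Re t>0$. Every limit equals $M$ on $[1,\infty)$, and hence everywhere. Thus $F_\Lambda(t)\to M$ for all $t>0$.
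\end{proof}

\begin{lem}\label{lem:fill}
Let $L\to\infty$ along a sequence, and let $h=h(L)\ge0$ tend to zero. Suppose that the profile under $\mu_{[0,L],h}$ converges in law to $u$. Then, almost surely, $|u|\le M$, and up to a null set $\{u>0\}$ is an interval, possibly empty, on which $u=M$.
\end{lem}

\begin{proof}
The bound $|u|\le M$ follows from Lemma \ref{lem:upper}. Fix rationals $0<a<b<b'<a'<1$ and $0<\kappa<1$. We show that, almost surely,
\begin{equation}\label{eq:fill}
\int_a^bu>3\kappa\ \text{ and }\ \int_{b'}^{a'}u>3\kappa\quad\Longrightarrow\quad u=M\text{ a.e. on }[b,b'].
\end{equation}
The lemma follows by applying this near any two Lebesgue points at which $u>0$.

Let $z$ be the smallest integer in $(\lfloor aL\rfloor,bL]$, and $z'$ the largest integer in $[b'L,\lfloor a'L\rfloor)$, such that
\[
\int_{\lfloor aL\rfloor}^z(\sigma-\kappa)\ge\kappa L,\qquad\int_{z'}^{\lfloor a'L\rfloor}(\sigma-\kappa)\ge\kappa L.
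\]
For large $L$, both exist whenever the profile satisfies the two hypotheses in \eqref{eq:fill}. The event $\{z=i,z'=j\}$ depends only on the path outside $(i,j)$. We may therefore apply (P5) to $I=[z,z']$.

We have $z-\lfloor aL\rfloor\ge\kappa L$, and the minimality of $z$ gives
\[
\int_{z-s}^z(\sigma-\kappa)\ge-2\qquad(0\le s\le\kappa L).
\]
For $r\ge0$, integration by parts yields
\[
\int_0^{\kappa L}\frac{\sigma(z-s)}{(1+r+s)^2}\,ds\ge\frac{\kappa}{1+r}-\frac1L-\frac2{(1+r)^2}.
\]
By \eqref{eq:K}, $K(z+r,z-s)=\frac\alpha2(1+r+s)^{-2}(1+o(1))$ as $r\to\infty$, uniformly in $s\ge0$. The range $s>\kappa L$ contributes $O(1/L)$ to the field. Hence there are $r_0$ and $C$, depending on $\kappa$, such that
\[
\int_0^zK(z+r,y)\sigma(y)\,dy\ge\frac{\alpha\kappa}{4(1+r)}-C\,\mathbf 1_{\{r\le r_0\}}-\frac CL.
\]
The same estimate holds at $z'$. Since $h\ge0$, the conditional field in $I$ is at least $tf_I-e_I$. Here $t>0$ is fixed, and $e_I\ge0$ is a deterministic function with $\|e_I\|_1+\|e_I\|_\infty\le C$.

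The density of $\mu_{I,tf_I-e_I}$ with respect to $\mu_{I,tf_I}$ is at most $e^{2C}$. Also $|I|\ge(b'-b)L$. By (P1), (P5) and Lemma \ref{lem:weak}, for every $\eta>0$,
\[
\mu_{[0,L],h}\big(z,z'\text{ exist and }m_{[z,z']}<M-\eta\big)\to0.
\]
Since $u\le M$, the supremum of $L^{-1}\int_J(\sigma-M)$ over intervals $J\subset[0,L]$ tends to zero in probability. We may thus replace $m_{[z,z']}$ by $m_{[bL,b'L]}$ in the last display.

The profiles that satisfy the hypotheses in \eqref{eq:fill} and have average less than $M-\eta$ on $[b,b']$ form an open set. Its probability tends to zero, so it is null for $u$. This proves \eqref{eq:fill}.
\end{proof}

\subsection{The free interval}

If $M=0$, Theorem \ref{thm:free} follows from Lemma \ref{lem:upper}. In this subsection we assume $M>0$.

\begin{lem}\label{lem:nonzero}
There is $c>0$ such that $\mu_\Lambda(m_I^2)\ge c$ for all intervals $I\subset\Lambda$ with integer endpoints.
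\end{lem}

\begin{proof}
Let $m(L,h)=\mu_{[0,L],h}(m_{[0,L]})$. This function is continuous and strictly increasing in $h$, and it is concave for $h\ge0$ by (P3). Define $h_L$ by $m(L,h_L)=M/2$.

By \eqref{eq:pressure}, $hL\,m(L,h)\ge hLM-O(\log L)$. Hence $h_L\to0$. By (P2), $h_{5L}\le h_L$. We claim that $Lh_L$ is bounded along the powers of $5$.

Suppose not, and consider the successive maxima of this sequence. Consecutive terms grow by a factor of at most $5$, so we obtain a sequence of lengths with
\begin{equation}\label{eq:record}
Lh_L\to\infty,\qquad h_{5L}\ge h_L/5.
\end{equation}
Consider $\mu_{\Lambda,h_L}$ with $\Lambda=[0,5L]$, and put $J=[L,4L]$. A unit cell of $J$ lies in $L$ integer translates of $[0,L]$, all contained in $\Lambda$. Apply (P2) to each of them and average. This shows that the mean spin on the cell is at least $m(L,h_L)=M/2$.

By (P1) and concavity, for every interval $I\subset\Lambda$,
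\[
\Var(S_I)\le\Var(S_\Lambda)\le 5L/h_L=o(L^2).
\]
Every limit of the profile is therefore deterministic, and at least $M/2$ on $[1/5,4/5]$. By Lemma \ref{lem:fill}, it equals $M$ there.

Put $G_L(t)=\mu_{\Lambda,th_L}(m_J)$. We have shown that $G_L(1)\to M$. By (P1) and Lemma \ref{lem:upper}, $G_L(t)\to M$ for every $t\ge1$. As in Lemma \ref{lem:weak}, (P4) extends this to every $t>0$. In particular,
\[
m(5L,h_L/10)\ge\tfrac35\,G_L(1/10)\to\tfrac35M>\tfrac12M.
\]
Thus $h_{5L}<h_L/10$ for large $L$, which contradicts \eqref{eq:record}. The claim follows.

For $L=5^n$, concavity gives $M/2\le Lh_L\,\mu_{[0,L]}(m_{[0,L]}^2)$, so $\mu_{[0,L]}(m^2_{[0,L]})\ge c$. Any $I$ contains an interval of length $5^n>|I|/5$, and (P2) gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $u$ be a subsequential limit of the profile. Apply Lemma \ref{lem:fill} to $u$ and to $-u$. It follows that $u$ is a step function with values in $\{-M,0,M\}$, and that each nonzero value is taken on an interval. Call $x\in(0,1)$ \emph{regular} if $u$ is almost surely constant near $x$. All but countably many points are regular.

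\emph{Step 1: the value $0$ does not occur.} Let $x$ be regular and put $p=\PP(u(x)=0)$. Lemma \ref{lem:nonzero}, applied to intervals shrinking to $x$, gives $p<1$. We now weaken the interaction and use the fact that the Lee--Yang property must persist. The idea is related to Newman's work \cite{Newman}.

By \eqref{eq:K}, there is $\lambda>0$ such that $K\ge2\lambda/|B|^2$ on $B\times B$ for every interval $B$ with $|B|\ge1$. Multiplying the Boltzmann weight by $\exp(-\lambda\sum_jm_{B_j}^2)$, with disjoint $B_j$, therefore leaves the kernel nonnegative.

Let $I\subset[0,1]$ be an interval centred at $x$, divided into equal parts $I_1,\dots,I_k$. Write $u_I$ for the average of $u$ on $I$. Apply (P4) with $B_j=LI_j$, rounded to integer endpoints, and let $L\to\infty$. By Hurwitz's theorem,
\[
t\mapsto\E\exp\Big(tu_I-\lambda\sum_{j=1}^ku_{I_j}^2\Big)
\]
has no zeros in $\Re t>0$. Now shrink $I$ to $x$ with $k$ fixed. The same is then true of
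\[
t\mapsto p+(1-p)e^{-\lambda kM^2}\cosh(tM).
\]
If $p>0$ and $k$ is large, this function vanishes at
\[
tM=i\pi+\operatorname{arcosh}\frac{pe^{\lambda kM^2}}{1-p},
\]
which has positive real part. Hence $p=0$. So $|u|=M$ almost everywhere, and $u$ changes sign at most once.

\emph{Step 2: a change of sign can occur only at $1/2$.} Let $x_1<x_2<x_3$ be regular and put $s_i=u(x_i)/M$. By (P1), the logarithm of the joint Laplace transform of three interval averages has nonnegative mixed derivatives. Let $L\to\infty$ and then shrink the intervals to the points $x_i$. We find that $\Phi(t)=\E\exp(\sum_it_is_i)$ satisfies
\[
\Phi(t)\Phi(t')\le\Phi(t\vee t')\Phi(t\wedge t')\qquad(t,t'\in\R^3).
\]
Take $t=T(1,-1,-1)$ and $t'=T(-1,-1,1)$, divide by $e^{6T}$, and let $T\to\infty$. For the law of $(s_1,s_2,s_3)$ we get
\[
\PP(+,-,-)\,\PP(-,-,+)\le\PP(+,-,+)\,\PP(-,-,-)=0.
\]
The law of $u$ is invariant under $u\mapsto-u$. Hence a change of sign cannot have positive probability both in $(x_1,x_2)$ and in $(x_2,x_3)$. It can therefore occur at only one deterministic point of $(0,1)$. By reflection symmetry, that point is $1/2$.

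\emph{Step 3: there is no change of sign at $1/2$.} Let $J=[2L/5,3L/5]$. For large $L$, it lies in the right half of $\Lambda'=[0,\lfloor3L/4\rfloor]$. Steps 1 and 2, applied to $\Lambda'$, give $\mu_{\Lambda'}(m_J^2)\to M^2$. By (P2), $\E u_{[2/5,3/5]}^2\ge M^2$. Thus $u$ is almost surely constant, and its sign is uniform by symmetry.
\end{proof}

\subsection{Stability of the ordered phase}

We use the random-cluster model with $q=2$; see \cite{Grimmett}. An edge of \emph{weight} $w$ has parameter $1-e^{-w}$, and parallel edges add their weights. If the weights are twice the Ising couplings, then giving independent uniform signs to the clusters produces the Ising measure in zero field.

The random-cluster measure increases with the weights and with the wiring of vertices. In particular, given all other edges, its restriction to a subgraph dominates the free measure on that subgraph. Suppose also that $F$ is a set of edges of total weight $w$ between two vertex sets, each of which is already connected by open edges outside $F$. Then
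\begin{equation}\label{eq:closed}
\PP(\text{all edges of $F$ are closed}\mid\text{the other edges})\le\frac{2e^{-w}}{2e^{-w}+1-e^{-w}}\le2e^{-w}.
\end{equation}

The next lemma adapts the renormalization argument of \cite{DGT}, which goes back to \cite{NS,IN}, to a diluted chain.

\begin{lem}\label{lem:dilute}
For every $b>1$ there are $\eta,w_0>0$ such that the following holds. Let the sites of $\Z$ be occupied independently with a common probability at least $1-\eta$. Join occupied sites $i,j$ with weight $b/(|i-j|+1)^2$ if $|i-j|\ge2$, and with weight $w_0$ if $|i-j|=1$. Then, for arbitrarily large $N$, the free random-cluster model on the occupied sites of $[0,2N)$ has a cluster of at least $3N/2$ sites with probability at least $1/2$. The probability includes the choice of occupied sites.
\end{lem}

\begin{proof}
Choose $\gamma\in(3/4,1)$ and $a\in(0,1)$ with $ab\gamma^2>1$. For a large integer $k_0$, set
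\[
k_n=2^nk_0,\qquad d_n=\lceil k_n^a\rceil,\qquad N_{n+1}=k_nN_n,\qquad\gamma_{n+1}=\gamma_n-\frac{d_n+2}{k_n},
\]
with $N_0=\gamma_0=1$. We take $k_0$ so large that, for all $n$,
\begin{equation}\label{eq:k0}
\gamma_n\ge\gamma,\qquad4k_n\exp\big(-b\gamma^2(\log d_n-2)\big)\le\tfrac18.
\end{equation}
A block of $2N_n$ consecutive sites is \emph{good} if the configuration restricted to it has a cluster of at least $2N_n\gamma_n$ sites. Otherwise it is \emph{bad}. Let $p_n$ be the probability that a block is bad under its own free measure.

Write $N,k,d$ for $N_n,k_n,d_n$. The block $B=[0,2kN)$ contains the blocks $B_i=[iN,(i+2)N)$ for $0\le i\le2k-2$. Since $\gamma_n>3/4$, the large clusters of two consecutive good blocks intersect. Hence $B$ is good if all the $B_i$ are good.

By domination, the probability that two disjoint $B_i$ are bad is at most $2k^2p_n^2$. In the remaining case, some $B_i$ is bad and all $B_j$ with $|j-i|\ge2$ are good. If $i<2d$ or $i>2k-2-2d$, one cluster contains the large clusters of at least $k-d-2$ disjoint blocks, and $B$ is good.

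Suppose then that $2d\le i\le2k-2-2d$. The large clusters of the $B_j$ with $j\le i-2$ form a connected set $U$, and those with $j\ge i+2$ form a connected set $V$. If an open edge joins $U$ to $V$, then $B$ is good. Counting only the blocks $B_{i-2s}$ and $B_{i+2t}$, we see that the total weight between $U$ and $V$ is at least
\[
b\gamma^2\sum_{s,t=1}^d\frac1{(s+t+1)^2}\ge b\gamma^2(\log d-2).
\]

Consider the event that all $B_j$ with $|j-i|\ge2$ are good and no open edge joins $U$ to $V$. For any set of occupied sites, \eqref{eq:closed} bounds its probability by $2\exp(-b\gamma^2(\log d-2))$. This event does not involve the edges inside $B_i$. Given it, $B_i$ is bad with at most its free probability, whose average over the occupied sites is $p_n$. Summing over $i$ and using \eqref{eq:k0}, we get
\[
p_{n+1}\le2k_n^2p_n^2+p_n/8.
\]

Finally, $p_0\le2\eta+2e^{-w_0}$. Choose $\eta$ and $w_0$ so that $p_0\le1/(16k_0^2)$. By induction, $p_n\le1/(16k_n^2)$ for all $n$.
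\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:open}]
Throughout, $M$ denotes the value at the original parameters. Choose $0<\theta<M$ and $b$ with $1<b<\alpha\theta^2$. Let $\eta$ and $w_0$ be given by Lemma \ref{lem:dilute}. Fix an integer $R$ with $b\sum_{s,t=1}^R(s+t)^{-2}\ge w_0$.

Let $\ell$ be a large multiple of $R$, and divide $\Lambda=[0,\ell]$ into equal intervals $I_1,\dots,I_R$. By \eqref{eq:K}, if $\ell$ is large then
\begin{equation}\label{eq:margin}
2\theta^2K(x,y)\ge b/\rho^2\qquad\text{whenever }\rho\ge\ell/R\text{ and }|x-y|\le\rho,
\end{equation}
for all couplings sufficiently close to $\alpha$. By Theorem \ref{thm:free}, the quantity
\[
D=\mu_\Lambda\Big((m_\Lambda^2-M^2)^2+\sum_{s=1}^R(m_{I_s}-m_\Lambda)^2\Big)
\]
is as small as we wish when $\ell$ is large. With $\ell$ fixed, it stays small for nearby parameters, and for the corresponding $\delta$-chains with $\delta$ small.

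Consider the random-cluster representation of such a $\delta$-chain on $\Lambda$. For a cluster $Q$, let $v_Q$ and $v_{Q,s}$ be the fractions of $\Lambda$ and of $I_s$ that it covers. Put $X=\sum_Qv_Q^2$ and $Y=\sum_Qv_Q^4$. Averaging over the signs of the clusters gives
\[
D=\E\Big((X-M^2)^2+2(X^2-Y)+\sum_{s,Q}(v_{Q,s}-v_Q)^2\Big).
\]
All three terms are nonnegative, and $\max_Qv_Q^2\ge Y/X$. So if $D$ is small enough, then with probability at least $1-\eta$ some cluster covers a fraction at least $\theta$ of every $I_s$. In that case we call $\Lambda$ occupied and select one such cluster.

Now tile $[0,2N\ell]$ by translates of $\Lambda$. Its random-cluster measure dominates the following two-stage construction. First sample independent free configurations in the tiles. Then contract the selected clusters, and sample the random-cluster model on the edges between them. The domination follows by coupling the edges inside the tiles first, and then using monotonicity in the wiring.

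By \eqref{eq:margin}, the weight between the selected clusters of tiles $i$ and $j$ is at least $b/(|i-j|+1)^2$. For adjacent tiles, applying \eqref{eq:margin} to pairs of subintervals gives a weight of at least $b\sum_{s,t=1}^R(s+t)^{-2}\ge w_0$.

Lemma \ref{lem:dilute} now shows that, with probability at least $1/2$, some cluster covers a fraction $3\theta/4$ of $[0,2N\ell]$. Hence the mean of $m_{[0,2N\ell]}^2$ is at least $\theta^2/4$, for a sequence $N\to\infty$ that does not depend on $\delta$. In case (SB), let $\delta\to0$. By Lemma \ref{lem:upper}, the order parameter at the new parameters is at least $\theta/2$.
\end{proof}

\subsection{The droplet estimate and conclusion}

\begin{proof}[Proof of Proposition \ref{prop:droplet}]
We work under $\mu^+_\Lambda$ with $\Lambda=[0,L]$. Let $z\in[L/8,L/4]$ and $z'\in[3L/4,7L/8]$; in case (I) these are integers. All estimates are uniform in $z$ and $z'$. Call $z$ a \emph{point of increase} if $S_{[x,z]}>0$ and $S_{[z,y]}>0$ whenever $0\le x<z<y\le L$.

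We first show that $z$ and $z'$ are both points of increase with probability at least $c$. Take an integer $N\ge4L/M$. Count the integers $k\in[0,N)$ such that $S_{[k,j]}\ge0$ for all integers $j\in[k,N]$. There are at least $S_{[0,N]}$ of them, because $\min_{j\ge k}S_{[0,j]}$ increases only at such $k$, and by at most $1$. Since $M_N(0)\ge M$, some $k\in[L,N-L]$ has this property with $\mu^+_{[0,N]}$-probability at least $M/2$.

By translation and (P1), for each integer $i\in\Lambda$,
\[
\mu_\Lambda^+\big(S_{[i,j]}\ge0\text{ for all integers }j\in[i,L]\big)\ge M/2.
\]
The same bound holds for sums to the left of $i$. Impose the left condition at $\lfloor z\rfloor-2$, the right condition at $\lfloor z\rfloor+3$, and $\sigma=1$ in between. The last event has probability at least $c$ by (P5). Together these conditions make $z$ a point of increase. They are increasing events, as are the corresponding conditions at $z'$, so (P1) proves the assertion.

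Let $\tilde\sigma$ be obtained by reversing $\sigma$ on $[z,z')$. Let $2^n$ be the largest power of two not exceeding $L/8$. By \eqref{eq:K}, the ratio of the Boltzmann weights of $\tilde\sigma$ and $\sigma$ is $\exp(-2V_z-2V_{z'}+O(1))$, where
\[
V_z=\int_0^{2^n}\!\!\int_0^{2^n}K(z-s,z+t)\sigma(z-s)\sigma(z+t)\,ds\,dt.
\]
Split this integral into the regions $2^j<\max(s,t)\le2^{j+1}$, together with the unit square. Each part is bounded by $C$, and $(s+t)^{-2}$ has integral $\log2$ over each region. On a region, approximate the kernel by a step function on a fixed fine grid and apply Lemma \ref{lem:upper}. The $j$-th part is then at most $\frac\alpha2M^2\log2+o(1)$ with probability $1-o(1)$ as $j\to\infty$. Summing over $j$ gives
\[
\mu^+_\Lambda\Big(\big(V_z-\tfrac\alpha2M^2\log L\big)_+\Big)=o(\log L),
\]
and likewise for $z'$.

By Lemmas \ref{lem:upper} and \ref{lem:weak}, the averages of $\sigma$ on $[0,z]$, $[z,z']$ and $[z',L]$ all tend to $M$ in probability. Since $z'-z\ge L/2$, the following three statements hold together with probability at least $c/2$:
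\begin{itemize}
\item $z$ and $z'$ are points of increase of $\sigma$;
\item the ratio of the weights is at least $L^{-2\alpha M^2-o(1)}$;
\item the average of $\tilde\sigma$ on $\Lambda$ is at most $M/2$.
\end{itemize}

On this event, $x\mapsto\int_0^x\tilde\sigma$ has its unique maximum on $[0,L/2]$ at $z$, and its unique minimum on $[L/2,L]$ at $z'$. Thus $\tilde\sigma$ determines $(\sigma,z,z')$. In case (I), reversal preserves $\PP_0$, and we sum over $z$ and $z'$. In case (SB), reversal adds two points to the Poisson process, and by the Mecke formula we integrate with respect to $\Delta^2\,dz\,dz'$. In either case,
\[
\mu_\Lambda^+(m_\Lambda\le M/2)\ge cL^2\cdot L^{-2\alpha M^2-o(1)}.
\]
The left side is at most $1$, so $\alpha M^2\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By definition, $M(\alpha)=0$ for $\alpha<\alpha_c$. For $\alpha>\alpha_c$, Proposition \ref{prop:droplet} gives $\alpha M(\alpha)^2\ge1$. Hence $\alpha_c\ge1$, and right continuity gives $\alpha_cM(\alpha_c)^2\ge1$.

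If this inequality were strict, Proposition \ref{prop:open} would give $M(\alpha)>0$ for some $\alpha<\alpha_c$, which is impossible. So $\alpha_cM(\alpha_c)^2=1$. For $\alpha>\alpha_c$, monotonicity gives $\alpha M(\alpha)^2\ge\alpha/\alpha_c>1$.
\end{proof}

\end{document}
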